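\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}_\lambda}
\newcommand{\cL}{\mathcal{L}_\lambda}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textbf{Exact Lagrangian submanifolds in plumbings of spheres}}
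\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_T$ be the plumbing of copies of $T^\ast S^n$ along an arbitrary finite tree $T$. For even $n\geq4$, we prove that every closed exact Lagrangian submanifold of $M_T$ is homotopy equivalent to a connected sum of $g\geq0$ copies of $S^1\times S^{n-1}$, and that its homology class is a primitive root of the Kac--Moody root system of $T$. For all $n\geq3$ we prove a mod $2$ homological version. Nothing is assumed about orientability or the Maslov class. The proof twists the microlocal sheaf category of $M_T$ by a class in $H^n(M_T)$, which turns it into the periodic derived category of a deformed preprojective algebra.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Gromov \cite{mg} showed that $\C^n$ has no closed exact Lagrangian submanifolds. For a Liouville manifold which does have some, one would like a list of the possible topological types. The model answer is the one for cotangent bundles, which grew out of \cite{fss,dn}. (All Lagrangians in this paper are connected.)

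\begin{theorem}[\cite{ma,tk}]\label{theorem:nearby}
A closed exact Lagrangian submanifold in the cotangent bundle of a closed manifold is homotopy equivalent to the zero section.
\end{theorem}

The next examples are plumbings. Given a finite tree $T$ with vertex set $I$, let $M_T$ be the plumbing of copies of $T^\ast S^n$ along $T$. It retracts onto a union of Lagrangian spheres $S_i$, $i\in I$, which meet once for each edge. When $T$ is a Dynkin diagram, $M_T$ is the Milnor fiber of a simple singularity. Ritter treated these in the lowest dimension by deforming symplectic cohomology along $H^2(M_T)$.

\begin{theorem}[\cite{ar}]
If $n=2$ and $T$ is a Dynkin diagram, then every closed exact Lagrangian submanifold of $M_T$ is a sphere.
\end{theorem}

For $n\geq3$ the group $H^2(M_T)$ vanishes. Abouzaid and Smith worked instead with twisted complexes in the $\Z$-graded Fukaya category, and settled the case of a single edge.

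\begin{theorem}[\cite{as}]
If $n\geq3$ and $T=A_2$, then every closed exact Lagrangian submanifold of $M_T$ with vanishing Maslov class is a homotopy sphere.
\end{theorem}

For $T$ of type $A$, Seidel \cite{ps} proved that a Lagrangian rational homology sphere which is \textit{Spin} has primitive homology class. Beyond the Dynkin diagrams, spheres are no longer the only examples.

\begin{example}\label{example:star}
Let $T$ be the star with center $0$ and leaves $1,\dots,g+3$. Let $S'$ be the Lagrangian surgery \cite{lp} of $S_0$ with the first $g+2$ leaves, and $S''$ its surgery with the last one. Over $S_0$, these spheres are graphs of exact forms $df'$ and $df''$ with poles at the respective plumbing points. One can arrange that $f'-f''$ has exactly $g+1$ critical points, all of index $n-1$ and with equal critical values. Surgery at these intersection points, with necks of equal size, gives an exact Lagrangian $\#^g(S^1\times S^{n-1})$. For $g=1$, compare \cite{ak}.
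\end{example}

Obstructions from symplectic cohomology, such as the dilations of Seidel--Solomon \cite{ss}, apply to many more Liouville manifolds, but they mainly rule out aspherical Lagrangians. The starting point of this paper is a result of that kind.

\begin{theorem}[\cite{yl}]
If $p$ is a Brieskorn--Pham polynomial, then the affine conic bundle $\{xy+p(z)=1\}$ contains no closed, orientable, aspherical exact Lagrangian submanifold.
\end{theorem}

In Section 5 of \cite{yl}, Li suggests that $M_T$ should contain no exact Lagrangian torus for any tree $T$ once $n\geq3$. His argument needs the torus to be homologically non-trivial, a property which he relates to Eliashberg's regular Lagrangian conjecture.

\subsection{New results}

We prove an analogue of Theorem \ref{theorem:nearby} for all trees. For even $n$, let $(\cdot,\cdot)$ be the intersection form on $H_n(M_T;\Z)=\Z^I$, with the sign for which $([L],[L])=\chi(L)$ for a Lagrangian $L$. Orient the spheres so that the classes $\alpha_i=[S_i]$ of adjacent spheres pair to $-1$. The $\alpha_i$ are then the simple roots of the Kac--Moody root system of $T$.

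\begin{theorem}\label{theorem:main}
Let $T$ be any finite tree, let $n\geq4$ be even, and let $L\subset M_T$ be a closed exact Lagrangian submanifold. Then $L$ is orientable, $[L]$ is a primitive root, and $L$ is homotopy equivalent to $\#^g(S^1\times S^{n-1})$, where $2-2g=([L],[L])$.
\end{theorem}

For $g=0$ the connected sum means $S^n$. By Example \ref{example:star}, every $g$ occurs for some tree. In odd dimensions our method works only in characteristic $2$. There it does not determine the homotopy type, but it gives the following.

\begin{theorem}\label{theorem:mod2}
Let $T$ be any finite tree, let $n\geq3$, and let $L\subset M_T$ be a closed exact Lagrangian submanifold. Then
\begin{itemize}
\item[(i)] the Maslov class $\mu_L\in H^1(L;\Z)$ is divisible by $n-2$;
\item[(ii)] $[L]\neq0$ in $H_n(M_T;\F_2)$;
\item[(iii)] $H^j(L;\F_2)=0$ for $2\leq j\leq n-2$.
\end{itemize}
\end{theorem}

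\begin{corollary}
For $n\geq4$, no plumbing $M_T$ contains an exact Lagrangian torus. If $n$ is also even, a closed exact Lagrangian submanifold is a homotopy sphere if its class is a real root, and has non-trivial free fundamental group otherwise.
\end{corollary}

\begin{remark}
The Maslov class need not vanish. In Example \ref{example:star} with $g\geq1$, resolve one intersection point the other way, after changing its critical value slightly to keep the result exact. This creates a loop of Maslov index $\pm(n-2)$.
\end{remark}

Here is the idea of the proof. Take coefficients in $K=k[u^{\pm1}]$, where $k$ is a field and $u$ has degree $n-2$. The microlocal sheaf category of $M_T$ can then be twisted by any $\lambda\in H^n(M_T;k)$, and the result is the $(n-2)$-periodic derived category of the deformed preprojective algebra $\Pi^\lambda$. By work of Nadler--Shende \cite{ns}, which is our main symplectic input, this category contains the category of $\lambda$-twisted local systems on $L$. We use three choices of $\lambda$.

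In characteristic $p$ and for general $\lambda$, a generic finite-dimensional $\Pi^\lambda$-module is defined over a division algebra of degree $p$. It follows that every twisted local system of finite rank deforms to one whose stalk has dimension divisible by $p$ in each degree. Cohomology classes of $L$ in intermediate degrees would produce local systems violating this.

In characteristic $0$ and for positive $\lambda$, there are no finite-dimensional modules. We then show that $\pi_1(L)$ is virtually free by means of the following algebraic result, which for extended Dynkin quivers in characteristic $0$ is due to Crawley-Boevey and Holland \cite{cbh}.

\begin{theorem}\label{theorem:hereditary}
If the deformed preprojective algebra of a connected non-Dynkin quiver has no non-zero finite-dimensional module, then it is hereditary.
\end{theorem}

Finally, a general $\lambda$ orthogonal to $[L]$ shows that $[L]$ is a root and that $\pi_1(L)$ has no torsion.

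\begin{remark}
Several of these ideas have precedents. The twisting is a higher degree version of Ritter's \cite{ar}, and twisted microlocal sheaves on plumbings of surfaces were computed by Bezrukavnikov--Kapranov \cite{bk}. Generic deformations were used to remove spherical objects by Huybrechts--Macr\`{i}--Stellari \cite{hms}. Controlling fundamental groups by local systems of infinite rank is an idea of Abouzaid \cite{ma}. For Brauer classes on quiver moduli, see \cite{rs}.
\end{remark}

Section \ref{section:sheaves} computes the twisted sheaf category, and Section \ref{section:generic} studies its generic objects. Theorems \ref{theorem:main} and \ref{theorem:mod2} are proved in Section \ref{section:argument}. Section \ref{section:general} discusses what remains open, and Appendix \ref{section:A} contains the proof of Theorem \ref{theorem:hereditary}.

\section{Twisted microlocal sheaves}\label{section:sheaves}

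From now on $n\geq3$, $m=n-2$ and $M=M_T$. We fix a closed exact Lagrangian $L\subset M$ and write $\pi=\pi_1(L)$. The plumbing along a subtree is a Liouville subdomain whose homology injects, and a root supported on a subtree is a root of that subtree. We may therefore enlarge $T$, and we assume that it is not a Dynkin diagram.

Let $k$ be an algebraically closed field, of characteristic $2$ if $n$ is odd, and put $K=k[u^{\pm1}]$ with $|u|=m$. This is a commutative dg algebra. A $K$-module is determined by its cohomology, which we regard as a $\Z/m$-graded vector space. Modules and local systems of $K$-modules are always meant in the derived sense.

\subsection{Sheaf quantization}

Equip $M$ with a Liouville form whose skeleton is $\bigcup S_i$. Microsheaves of $K$-modules on $M$ depend on a choice of \textit{Maslov data}. The choices form a torsor over the maps $M\to B\Pic(K)$, where $\Pic(K)$ is the space of invertible $K$-modules \cite{ns}. Since $TM$ is stably trivial, we can fix a stable polarization, which provides a base point. Now $M$ is homotopy equivalent to a wedge of $n$-spheres, and
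\[
\pi_nB\Pic(K)=H^{2-n}(K)=k\cdot u^{-1}.
\]
Hence every $\lambda\in H^n(M;k)=k^I$ determines Maslov data. Let $\cD$ be the resulting category of microsheaves on the skeleton.

Let $\cL$ be the category of microsheaves on the Legendrian lift of $L$. It is the category of local systems of $K$-modules on $L$, of any rank, twisted by the map $L\to B\Pic(K)$ which compares our Maslov data with the fiber polarization of $T^\ast L$.

\begin{theorem}[\cite{ns}]
There is a fully faithful exact $K$-linear functor $\psi:\cL\to\cD$.
\end{theorem}

This is the functor in \cite{ns}, Theorem 1.3. The trivialization of the twist assumed there serves to identify its source with ordinary local systems. We need one more property of the construction; compare \cite{wl}, where left adjoints of such functors are used.

\begin{lemma}\label{lemma:limits}
The functor $\psi$ preserves limits and colimits.
\end{lemma}
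\begin{proof}
For a stable polarization, $\psi$ realizes a microsheaf as a sheaf on Euclidean space, moves it by a contact isotopy to obtain a family $F_s$ for $0<s\leq1$, takes nearby cycles at $s=0$, and microlocalizes. General Maslov data are handled by descent. Only the nearby cycles require comment.

The microsupports of the $F_s$ accumulate on a fixed isotropic set. Around any point there is a shrinking family of balls $B$ whose conormals miss this set. By noncharacteristic propagation, the stalk of the nearby cycles at that point is $\Gamma(B,F_s)\cong\Gamma(\overline{B},F_s)$, for small $B$ and $s$ which do not depend on the sheaf; see \cite{ns}, Sections 2.1 and 4.1. Sections over $B$ commute with limits, and sections over $\overline{B}$ commute with colimits. For the same reason, limits and colimits of sheaves microsupported on the limiting set are computed stalkwise.
\end{proof}

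In particular, the essential image of $\psi$ is closed under limits, colimits, extensions and summands.

The twist on $L$ is a sum of two terms. The first is the Gauss map $L\to U/O\to B\Pic(K)$. It factors through $B\Pic(\Z)$, which has $\pi_1=\Z$ and $\pi_2=\Z/2$ as its only homotopy groups, and on $\pi_1$ it is the Maslov class \cite{sg,ns}. In characteristic $2$ it factors through $B\Pic(\F_2)=S^1$. So if $\mathrm{char}(k)=2$ or $H^2(L;\F_2)=0$, it is the composite of $\mu_L:L\to S^1$ with the loop given by $K[1]$. As $K[m]\cong K$, it is null-homotopic under the following condition:
\begin{equation}\label{eq:star}
m\textrm{ divides }\mu_L,\quad\textrm{and either }\mathrm{char}(k)=2\textrm{ or }H^2(L;\F_2)=0.
\end{equation}
For even $n$, this condition makes $\mu_L$ even, so $L$ is orientable.

The second term is the restriction of $\lambda$. It factors through the $(n-1)$-connected cover of $B\Pic(K)$. As $\dim L=n$, it is determined by the scalar $t=\lambda\cdot[L]\in k$.

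A local system on $S^{n-1}$ is a $K$-module with an endomorphism of degree $2-n$, its \textit{monodromy}. Triangulate $L$ and fix an $n$-simplex $\sigma$. Under (\ref{eq:star}), an object of $\cL$ is a local system on $L\setminus\mathrm{int}(\sigma)$, with a homotopy between its monodromy on $\partial\sigma$ and $tu^{-1}$. For any $G\in\cL$ and $j\in\Z/m$, we write $G^j$ for the $j$th cohomology of the stalk at a base point. Under (\ref{eq:star}) this is a representation of $\pi$.

\subsection{Deformed preprojective algebras}

Orient $T$ to get a quiver $Q$, and form its double $\overline{Q}$ by adding a reverse arrow $a^\ast$ for each $a\in Q$. Regard $\lambda$ as a linear combination of the vertex idempotents, and put
\[
\rho(a,a^\ast)=\sum_{a\in Q}(aa^\ast-a^\ast a),\qquad\Pi^\lambda=k\overline{Q}/(\rho-\lambda).
\]
Let $\Gamma^\lambda$ be the dg algebra obtained from $k\overline{Q}$ by adding a loop $\tau_i$ of degree $-1$ at each vertex, with $d\sum\tau_i=\rho-\lambda$. Since $Q$ is not Dynkin, $\Gamma^\lambda\to\Pi^\lambda$ is a quasi-isomorphism. For $\lambda=0$ this follows from \cite{ee}, and the general case follows by filtering by path length.

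By \cite{cbk}, $\Pi^\lambda$ is $2$-Calabi--Yau. It has global dimension at most $2$, and $\Ext^2(V,W)$ is the cokernel of
\begin{equation}\label{eq:D}
D:\bigoplus_{(a:i\to i')\in\overline{Q}}\Hom_k(V_i,W_{i'})\to\bigoplus_{i\in I}\Hom_k(V_i,W_i),\qquad D(f)=\rho(a,f_{a^\ast})+\rho(f_a,a^\ast).
\end{equation}
For finite-dimensional modules, $\Ext^j(V,W)$ is dual to $\Ext^{2-j}(W,V)$, and the Euler form is the Cartan form $(\dim V,\dim W)$. Taking the trace of the relation gives
\begin{equation}\label{eq:trace}
\lambda\cdot\dim V=0\textrm{ in }k.
\end{equation}

For $\lambda=0$, the next proposition corresponds to the known description of the wrapped Fukaya category \cite{el,kl}.

\begin{proposition}\label{proposition:model}
For suitable orientations of the spheres $S_i$, the category $\cD$ is equivalent to the derived category of $\Gamma^\lambda\otimes_kK\simeq\Pi^\lambda\otimes_kK$. The components of a module at the vertices are the microstalks.
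\end{proposition}
\begin{proof}
Near a plumbing point, the skeleton is the union of the zero section and one fiber of $T^\ast\mathbb{R}^n$. Microsheaves on it are sheaves on $\mathbb{R}^n$ which are locally constant away from the origin. Such a sheaf consists of a local system $(V,x)$ on $S^{n-1}$, a stalk $A$, and a map from $A$ to the fiber of $x:V\to V[2-n]$. Writing $W$ for the cone of $A\to V$, this is the same as a pair of maps
\[
a:V\to W,\qquad a^\ast:W\to V[2-n],
\]
with $x=a^\ast a$. Up to shift, $W$ is the microstalk along the cotangent fiber. Its monodromy is a natural endomorphism of degree $2-n$ defined over $\Z$, hence an integer multiple of $aa^\ast$. The Fourier--Sato transform exchanges the two branches, so this monodromy is indivisible, as $a^\ast a$ is. It is therefore $\pm aa^\ast$.

Remove from each $S_i$ a small open disc missing the plumbing points. The rest of the skeleton is contractible, so the twist is trivial there. The complement in $S_i$ of the disc and the plumbing points is homotopy equivalent to a wedge of $(n-1)$-spheres, one for each edge at $i$. Gluing the local descriptions gives representations of $\overline{Q}$ in $K$-modules. As $T$ is a tree, we can normalize shifts so that $|a|=0$ and $|a^\ast|=2-n$.

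The boundary of the $i$th disc is the signed sum in $\pi_{n-1}$ of the small spheres. Its monodromy is thus a signed sum of the paths $aa^\ast$ and $a^\ast a$ at $i$. Filling in the disc, with clutching function given by $\lambda_i$, means choosing a homotopy $\tau_i$ from this sum to $\lambda_iu^{-1}$. Again because $T$ is a tree, we can make the signs those of $\rho$ by changing the signs of some $a^\ast$ and the orientations of some $S_i$. Multiplying all $a^\ast$ and $\tau_i$ by $u$ gives $\Gamma^\lambda\otimes K$.
\end{proof}

For $G\in\cL$ and $j\in\Z/m$, let $V^j(G)$ be the $\Pi^\lambda$-module $H^j(\psi G)$. For a field extension $\kappa\supset k$, a \textit{finite $\kappa$-object} of $\cL$ or $\cD$ is an object with an action of $\kappa$ whose stalk, respectively whose cohomology, is finite-dimensional over $\kappa$ in each degree.

\begin{lemma}\label{lemma:finite}
The functor $\psi$ preserves finite $\kappa$-objects. Every finite $\kappa$-object of $\cD$ is represented by finite-dimensional $\Pi^\lambda\otimes\kappa$-modules $V^j$, $j\in\Z/m$, and linear maps $\tau_i:V^j_i\to V^{j-1}_i$. Any such data define an object.
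\end{lemma}
\begin{proof}
By Lemma \ref{lemma:limits}, each microstalk of $\psi G$ is a functor of $G$ preserving limits and colimits, so it is corepresented by a compact object. Compact objects of $\cL$ are summands of finite iterated cones of the object corepresenting the stalk. This proves the first claim. Since $\Gamma^\lambda$ is semi-free, a module structure can be transferred to the cohomology. When the differential vanishes, the only condition left is $\rho=\lambda$.
\end{proof}

\section{Generic objects}\label{section:generic}

\begin{definition}
We say that $\lambda$ is of type (a) if $\mathrm{char}(k)=p>0$ and the $\lambda_i$ are linearly independent over $\F_p$. We say that it is of type (b) if $\mathrm{char}(k)=0$ and $\{v\in\Z^I\mid\lambda\cdot v=0\}=\Z\alpha$ for a positive imaginary root $\alpha$.
\end{definition}

In this section $\lambda$ is of one of these types. Both types are preserved by the Weyl group, and no real root is orthogonal to $\lambda$. In type (a), all dimension vectors of modules are divisible by $p$, by (\ref{eq:trace}).

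Let $Z_v$ be the variety of $\Pi^\lambda$-module structures with dimension vector $v$. It is smooth at every \textit{brick}, that is, at every module with only scalar endomorphisms. The \textit{fundamental region} consists of the non-zero $v\in\mathbb{N}^I$ with connected support and $(v,\alpha_i)\leq0$ for all $i$. For such $v$, either $(v,v)<0$, or the support is extended Dynkin and $v$ is a multiple of its minimal imaginary root $\delta$. In the second case, if $\lambda\cdot v=0$, let $\delta'$ be the smallest positive multiple of $\delta$ orthogonal to $\lambda$.

\begin{theorem}[\cite{cb}, Theorems 1.2 and 8.1]\label{theorem:CB}
For any parameter $\lambda$, if $\Pi^\lambda$ has a simple module of dimension vector $v$, then $v$ is a root and $Z_v$ is irreducible. Suppose $\lambda$ is of type (a) or (b), and let $v$ be in the fundamental region with $\lambda\cdot v=0$. Then a simple module of dimension vector $v$ exists if and only if $(v,v)<0$ or $v=\delta'$.
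\end{theorem}

Theorem 8.1 of \cite{cb} lists two further exceptional cases. In both, $v$ has an entry equal to $1$, and its restriction to some proper part of its support is orthogonal to $\lambda$. The first property is impossible in type (a), and the second in type (b).

\begin{proposition}\label{proposition:irreducible}
Every non-empty $Z_v$ is irreducible. Its geometric generic point is a direct sum of independent generic simple modules, whose dimension vectors are imaginary roots. In type (b), the generic module of dimension $r\alpha$ is simple if $(\alpha,\alpha)<0$, and has $r$ summands of dimension $\alpha$ if $(\alpha,\alpha)=0$.
\end{proposition}
\begin{proof}
Since $\lambda_i\neq0$, the reflection functor at $i$ is a Morita equivalence from $\Pi^\lambda$ to the algebra with reflected parameter, and it reflects dimension vectors (\cite{cbh}, Theorem 5.1). It identifies the moduli stacks of modules. After finitely many reflections we have $(v,\alpha_i)\leq0$ for all $i$. As $Z_v$ is a product over the components of the support, we may assume that $v$ is in the fundamental region. If $(v,v)<0$, Theorem \ref{theorem:CB} finishes the proof.

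Otherwise $v=r\delta'$, and all composition factors have dimension $\delta'$. By the Euler form, non-isomorphic ones have no extensions between them, and each such simple module $S$ has $\dim\Ext^1(S,S)=2$ and $\dim\Ext^2(S,S)=1$. The iterated self-extensions of $S$ are the finite-dimensional modules over its noncommutative deformation ring $k\langle\!\langle x,y\rangle\!\rangle/(w)$. The quadratic part of $w$ is non-zero by duality. Since $Z_{\delta'}$ is smooth at $S$, the ring surjects onto $k[\![x,y]\!]$, and comparison of associated graded rings shows that this map is an isomorphism.

A pair of commuting matrices deforms to a diagonalizable pair \cite{mt}. Hence every module in $Z_v$ deforms to a direct sum of $r$ modules from $Z_{\delta'}$, and such sums form an irreducible family.
\end{proof}

For $\mathbf{v}=(v^j)_{j\in\Z/m}$, the data in Lemma \ref{lemma:finite} are parametrized by the product $Z_\mathbf{v}$ of the $Z_{v^j}$ with the affine space of maps $\tau$. If non-empty, this variety is irreducible. Call a finite $\kappa$-object of $\cD$ \textit{generic} if, after a field extension, it is isomorphic to the object given by the generic point of some $Z_\mathbf{v}$. Call $G\in\cL$ generic if $\psi G$ is. An extension of scalars is a direct sum of copies of the original object, so it does not affect membership in the image of $\psi$.

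\begin{proposition}\label{proposition:generic}
Let $G$ be a generic finite $\kappa$-object of $\cL$.
\begin{itemize}
\item[(i)] If $m\geq2$, then after a field extension $G$ is a direct sum of objects whose images under $\psi$ are shifts of generic simple modules.
\item[(ii)] If $\lambda$ is of type (a), then $\dim_\kappa G^j$ is divisible by $p$ for every $j$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) The modules $V^j(G)$ and $V^{j-1}(G)$ are independent, and their simple summands move in families of positive dimension. They therefore have no common composition factor, and $\Ext^2(V^j,V^{j-1})=0$ by duality. So $\tau=D(f)$ for some $f$, with $D$ as in (\ref{eq:D}). The identity, together with the homotopies $\pm f$, is an isomorphism to the object with $\tau=0$. Now apply Proposition \ref{proposition:irreducible}.

(ii) Let $\D$ be the skew field of fractions of the Weyl algebra $k\langle x,y\rangle/(yx-xy-1)$. It has dimension $p^2$ over its center $\kappa_0=k(x^p,y^p)$. For $v=p\beta$, the $\D$-linear module structures on $\bigoplus_i\D^{\beta_i}$ form a variety $Z_v^\D$ over $\kappa_0$, which is a twisted form of $Z_v$. We claim that it has a smooth rational point if $v$ is in the fundamental region and either $(v,v)<0$ or $v=\delta'=p\delta$. Recall that if $a$ is a brick for the quiver $Q$, then the image of the linear map $\rho(a,\cdot)$ consists of all elements of total trace zero.

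If $(v,v)<0$, a general representation of $Q$ of dimension $v$ is a brick \cite{vk}. The $\D$-linear representations form an affine space over the infinite field $\kappa_0$, so one of them, $a$, is geometrically a brick. The linear equation $\rho(a,a^\ast)=\lambda$ is solvable over $\overline{\kappa}_0$, hence over $\kappa_0$. A solution is the required point.

If $v=p\delta$, choose a line $a=a_0+xa_1$ of representations of $Q$ of dimension $\delta$, passing through a brick and transverse to its orbit, which has codimension one. Over $k(x)$, take a conormal vector $b$ to the orbit. Thus $\rho(a,b)=0$, and we can scale $b$ so that $\tr\sum ba_1=-\lambda\cdot\delta$. Then there is $c$ over $k(x)$ with $\rho(a,c)=\lambda+\sum ba_1$. Over $\D$ we obtain
\[
\rho(a,by+c)=\rho(a,b)y-\sum ba_1+\rho(a,c)=\lambda.
\]
This is a rational point of $Z_v^\D$. It is smooth, because all modules of dimension $\delta'$ are simple. The claim follows.

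Up to reflection functors, each simple summand of each $V^j(G)$ is of one of these two kinds. Let $\kappa'$ be the function field of the product of the corresponding varieties $Z_v^\D$ with the affine space of $\D$-linear maps $\tau$. This product has a smooth rational point, so $\kappa'$ embeds in an iterated Laurent series field over $\kappa_0$. Hence $\D'=\D\otimes_{\kappa_0}\kappa'$ is still a division algebra.

The tautological object $X'\in\cD$ has an action of $\D'$, and over a common field extension it becomes $(\psi G)^{\oplus p}$. So $X'=\psi G'$ for an object $G'$ with an action of $\D'$. Each $(G')^j$ is a vector space over $\D'$, and therefore $p\dim_\kappa G^j=\dim_{\kappa'}(G')^j$ is divisible by $p^2$.
\end{proof}

\begin{proposition}\label{proposition:deform}
Let $G$ be a non-zero finite $\kappa$-object of $\cL$. There are a complete discrete valuation ring $O\supset\kappa$, with uniformizer $s$, and an object $\cG\in\cL$ with an action of $O$, such that:
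\begin{itemize}
\item[(i)] $G_\eta=\cG[s^{-1}]$ is generic, and $\dim V^j(G_\eta)=\dim V^j(G)$ for all $j$;
\item[(ii)] each $\cG^j$ is finitely generated over $O$, and there are exact sequences
\begin{equation}\label{eq:UC}
0\to\cG^j/s\to G^j\otimes_\kappa O/s\to\ker(s|\cG^{j+1})\to0,
\end{equation}
which are $\pi$-equivariant under (\ref{eq:star}).
\end{itemize}
In particular, $G_\eta\neq0$ and $\dim G^j_\eta\leq\dim G^j$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemma:finite}, $\psi G$ comes from a rational point of $Z_\mathbf{v}\otimes\kappa$. By irreducibility there is an $O$-point joining this point to the generic point. Let $X$ be the corresponding module. Then $X/s\cong\psi G\otimes_\kappa O/s$ is in the image of $\psi$. So are its iterated extensions $X/s^r$ and their limit $X$.

Write $X=\psi\cG$. The stalk of $\cG$ is derived $s$-complete, and its reduction modulo $s$ is finite-dimensional in each degree. Its cohomology groups are therefore finitely generated. The sequences (\ref{eq:UC}) come from the long exact sequence of multiplication by $s$.
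\end{proof}

\section{The main argument}\label{section:argument}

\subsection{Cohomology}

Here $k=\overline{\F}_p$ and $\lambda$ is of type (a).

\begin{lemma}\label{lemma:Maslov}
The Maslov class $\mu_L$ is divisible by $m$.
\end{lemma}
\begin{proof}
Take $p=2$. Let $d$ be the largest divisor of $m$ which divides $\mu_L$, and suppose that $d<m$. Parallel transport along a loop shifts stalks by the Maslov index, so every $G\in\cL$ satisfies $G^j\cong G^{j+d}$.

Since $\mu_L\neq0$, there is a connected double cover of $L$. The class $\lambda$ evaluates to $2t=0$ on it. Pushing forward a rank one local system from this cover gives a local system $W$ with stalk $K^2$, twisted by $\lambda$ alone. Next, consider $k[w^{\pm1}]$, where $|w|=d$ and $w^{m/d}=u$. With monodromy $w$, it is a local system on $S^1$ twisted by the loop $K[d]$. Its pullback $N$ along $\mu_L/d$ is twisted by the Gauss map alone, and $N\cong N[d]$.

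Thus $G=W\otimes N$ lies in $\cL$ and $G\cong G[d]$. The space $G^j$ has dimension $2$ if $d$ divides $j$, and vanishes otherwise. Since $G\cong G[d]$, at least two of the modules $V^j(G)$ are non-zero. By Propositions \ref{proposition:deform} and \ref{proposition:generic}, $G_\eta$ has at least two non-zero generic summands. By $d$-periodicity each of them has non-zero stalk in degree $0$, and this stalk has even dimension. So $\dim G_\eta^0\geq4$, contradicting $\dim G^0=2$.
\end{proof}

\begin{proposition}\label{proposition:vanishing}
Assume (\ref{eq:star}). Then $[L]\neq0$ in $H_n(M;\F_p)$. Moreover, let $E$ be a representation of $\pi$ over $k$ of dimension $r\equiv1\bmod p$, with $\End_\pi(E)=k$. If $r>1$, assume that $E$ has no one-dimensional composition factor. Then $H^j(L;E)=0$ for $2\leq j\leq n-2$, provided that $p=2$ or $j$ is even.
\end{proposition}
\begin{proof}
If $[L]=0$, then $t=0$ and the constant local system $G=K$ lies in $\cL$. The stalk of $G_\eta$ is then one-dimensional, contradicting Proposition \ref{proposition:generic}.

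Suppose that $H^j(L;E)\neq0$. Put $W=k\oplus E[j-1]$, and work in the dg algebra of simplicial cochains $C^\ast(L;\End W)\otimes K$. By Poincar\'{e} duality there are cocycles
\[
y\in C^j(L;\Hom(k,E)),\qquad y'\in C^{n-j}(L;\Hom(E,k))
\]
such that $y'y$ evaluates on $[L]$ to any prescribed $c\in k$. Both have odd total degree if $p\neq2$. The supertrace of $y'y+yy'$ is exact, and $E[j-1]$ is odd if $p\neq2$. So the trace of $yy'$ on $E$ also evaluates to $c$.

The trace identifies $H^n(L;\End E)$ with $k$, since this group is dual to $\End_\pi(E)$. As $r=1$ in $k$, it follows that $y'y+yy'$ is cohomologous to $c\,\epsilon_\sigma\cdot\mathrm{id}_W$, where $\epsilon_\sigma$ is the cochain dual to $\sigma$. Choose $z\in C^{n-1}(L;\End k\oplus\End E)$ with $y'y+yy'+dz=c\,\epsilon_\sigma\cdot\mathrm{id}_W$, and set
\[
\theta=y+u^{-1}(y'+z).
\]
This element has degree $1$. We have $y^2=(y')^2=0$, and any product of $z$ with $y$, $y'$ or $z$ has cochain degree above $n$. Hence
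\[
d\theta+\theta^2=cu^{-1}\epsilon_\sigma\cdot\mathrm{id}_W.
\]
So $\theta$ solves the Maurer--Cartan equation on $L\setminus\mathrm{int}(\sigma)$ and defines a local system there \cite{bs}, with monodromy $\pm cu^{-1}$ on $\partial\sigma$. For $c=\pm t$ we obtain an object $G\in\cL$ whose stalk consists of $G^0=k$ and $G^{1-j}=E$. The degrees $0$ and $1-j$ are distinct in $\Z/m$.

Apply Proposition \ref{proposition:deform}. Since $\dim G_\eta^0\leq1$ is divisible by $p$, it is zero. If $r=1$, then $G_\eta^{1-j}=0$ for the same reason, so $G_\eta=0$, a contradiction. Let $r>1$. By (\ref{eq:UC}) in degree $0$, one of $\cG^0$ and $\cG^1$ has a non-zero cyclic torsion submodule. Again by (\ref{eq:UC}), this submodule contributes a one-dimensional subquotient to the stalk of $G$ in two adjacent degrees. So $E$ has a one-dimensional composition factor, which is also a contradiction.
\end{proof}

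\begin{proof}[Proof of Theorem \ref{theorem:mod2}]
Part (i) is Lemma \ref{lemma:Maslov}. It implies (\ref{eq:star}) in characteristic $2$. Parts (ii) and (iii) then follow from Proposition \ref{proposition:vanishing} with $E=k$.
\end{proof}

For the rest of this section, $n\geq4$ is even. By Theorem \ref{theorem:mod2}, condition (\ref{eq:star}) holds in every characteristic, and $L$ is orientable. By Proposition \ref{proposition:vanishing}, $[L]$ is primitive.

\subsection{The fundamental group}

Take $k=\C$ and $\lambda=(1,\dots,1)$. By (\ref{eq:trace}), $\Pi^\lambda$ has no non-zero finite-dimensional module. So $\cL$ has no non-zero finite object, and $\Pi^\lambda$ is hereditary by Theorem \ref{theorem:hereditary}. Consequently every object of $\cD$ is isomorphic to its cohomology, and two morphisms which vanish on cohomology compose to zero. Call $G\in\cL$ \textit{pure} if $V=V^j(G)$ is non-zero for exactly one $j$. In that case $\End^0(G)=\End_{\Pi^\lambda}(V)$, and $\End^i(G)=0$ for $i\not\equiv0,1\bmod m$.

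Suppose that $\pi$ is infinite, and let $q:\widetilde{L}\to L$ be the universal cover. Represent $\lambda|_L$ by a cocycle $\xi$. The next homotopy group of $B\Pic(K)$ after $\pi_n$ lies in degree $2n-2\geq n+2$. By obstruction theory, twisted local systems on $\widetilde{L}$ with stalk $K$ are therefore classified by
\[
\mathcal{A}=\{b\in C^{n-1}(\widetilde{L};\C)\mid db=q^\ast\xi\}/dC^{n-2}(\widetilde{L};\C).
\]
Since $H^n(\widetilde{L};\C)=0$, this is an affine space over $H^{n-1}(\widetilde{L};\C)$. The group $\pi$ acts on it, and we write $\pi_\ell$ for the stabilizer of $\ell\in\mathcal{A}$.

\begin{lemma}\label{lemma:pure}
Suppose that $\pi_\ell$ is either $\pi$ or a finite normal subgroup. Then there is a finite subgroup $\Delta\subset\pi_\ell$, normal in $\pi$, such that $\ell$ descends to a local system $\ell'$ on the cover $q':L'=\widetilde{L}/\Delta\to L$, and $G=q'_!\ell'$ is pure.
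\end{lemma}
\begin{proof}
The stalk of $q_!\ell$ is $\C[\pi]$ in degree $0$. By adjunction, an endomorphism of $q_!\ell$ is a map $\ell\to\bigoplus_{\gamma\in\pi}\gamma^\ast\ell$. Its $\gamma$-component is non-zero on stalks exactly when it is an isomorphism. So the action on the stalk is a surjection
\begin{equation}\label{eq:End}
\End^0(q_!\ell)\to\C[\pi_\ell].
\end{equation}
Its kernel is nilpotent, because $L$ is a finite complex.

Let $e_j$ be projectors splitting $\psi(q_!\ell)$ into its cohomology modules. They are central modulo a square-zero ideal. A complex group algebra has no non-zero nilpotent ideal, and the support of a central idempotent generates a finite normal subgroup (\cite{dp}, Theorems 4.2.12 and 4.3.8). Thus the images $\bar{e}_j\in\C[\pi_\ell]$ are central. Let $\Delta$ be generated by their supports if $\pi_\ell=\pi$, and let $\Delta=\pi_\ell$ otherwise.

Averaging $b$ over $\Delta$ gives $\ell'$. The object $G$ is a summand of $q_!\ell$, cut out by a projector $e$ whose image $\bar{e}$ is the averaging idempotent of $\Delta$. For all but one $j$ we have $\bar{e}\bar{e}_j=0$, so $ee_je$ is nilpotent. It acts as the identity on $V^j(G)$, which must therefore vanish.
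\end{proof}

\begin{lemma}\label{lemma:cover}
In the situation of Lemma \ref{lemma:pure}, $H^j(L';\C)=0$ for $1\leq j\leq n-2$.
\end{lemma}
\begin{proof}
For $j=1$ this holds because $\Delta$ is finite. The functor $q'_!$ is faithful, so $H^j(L';\C)$ injects into $\End^j(G)$. This settles $2\leq j\leq n-3$.

Suppose that $0\neq y\in H^{n-2}(L';\C)$, and put $f=q'_!(u^{-1}y)\in\End^0(G)$. Then $f$ is non-zero, but it vanishes on stalks. Also $f^2=0$, since $L'$ is non-compact and $2n-4\geq n$. Regard $f$ as an endomorphism of the module $V$. As $\Pi^\lambda$ is hereditary, its cone is the sum of its cokernel and its shifted kernel. So the kernel, image and cokernel of $f$ come from objects $A$, $B$ and $C$ of $\cL$. With $Z$ the cone of $f$, we have exact triangles
\[
A\to G\xrightarrow{a}B,\qquad B\xrightarrow{b}G\to C,\qquad A[1]\to Z\to C,
\]
of which the last is split. Moreover $f=ba$, and $f^2=0$ gives $af=0$ and $fb=0$.

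For $j\neq0$ in $\Z/m$ we have $G^j=0$, so the composite $G^{j-1}\to Z^{j-1}\to C^{j-1}$ is onto. The second triangle gives $B^j=0$. Thus $B$, like $G$, has its stalk in degree $0$.

Pull back to the $(n-2)$-skeleton $\Sigma$ of $\widetilde{L}$, where the twist is trivial. Both $G$ and $B$ become constant. Indeed, the obstructions lie in $H^j(\Sigma)$ for $2\leq j\leq n-2$, with coefficients in endomorphisms of the stalk of degree $1-j\not\equiv0$. On $\Sigma$, the morphism $f$ is a diagonal matrix whose entries are the translates of $u^{-1}y$, and these are non-zero. The equations $af=0$ and $fb=0$ therefore force $a$ and $b$ to vanish on stalks.

Since $f$ vanishes on stalks, $Z^{-1}\cong G^0$. The third triangle then gives an exact sequence $0\to A^0\to G^0\to C^{-1}\to0$. Since $a$ vanishes on stalks, $A^0\to G^0$ is onto, and so $C^{-1}=0$. By the second triangle, $b$ is injective on stalks. Hence $B=0$ and $f=0$, a contradiction.
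\end{proof}

\begin{proposition}\label{proposition:vfree}
The group $\pi$ is virtually free.
\end{proposition}
\begin{proof}
We may assume that $\pi$ is infinite. We first show that it has no fixed point in $\mathcal{A}$. Suppose that $\pi_\ell=\pi$, take $\Delta$ and $G$ from Lemma \ref{lemma:pure}, and put $\bar{\pi}=\pi/\Delta$. By (\ref{eq:End}), the action on the stalk maps $\End^0(G)$ onto $\C[\bar{\pi}]$. By adjunction, its kernel is filtered by subquotients of the groups $H^j(L';\C[\bar{\pi}])$, with constant coefficients and with $j$ a positive multiple of $m$. These vanish by Lemma \ref{lemma:cover} and non-compactness.

So $\End_{\Pi^\lambda}(V)=\C[\bar{\pi}]$. This algebra acts strictly on $V$, hence coherently on $G$, and the stalk of $G$ is free of rank one over it. The derived tensor product $G\otimes_{\C[\bar{\pi}]}\C$ is then an object of $\cL$ with stalk $K$. No such object exists.

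Now $H^{n-1}(\widetilde{L};\C)$ is dual to $H^1_c(\widetilde{L};\C)$, the space of locally constant functions on the ends of $\pi$ modulo constants. If $\pi$ had one end, $\mathcal{A}$ would be a fixed point. If $\pi$ has two ends, it is virtually cyclic and we are done. So assume that it has infinitely many ends. It then acts on them with finite kernel, so it also acts on $\mathcal{A}$ with finite kernel. Each element outside the latter kernel fixes a proper closed affine subspace of the Fr\'{e}chet space $\mathcal{A}$. By Baire's theorem, some $\pi_\ell$ equals this kernel.

Lemmas \ref{lemma:pure} and \ref{lemma:cover} now provide a finite normal subgroup $\Delta$ such that, with $\bar{\pi}=\pi/\Delta$,
\begin{equation}\label{eq:group}
H^j(\bar{\pi};E)\cong H^j(L;E)\textrm{ for all }j\leq n-2\textrm{ and all }\C[\bar{\pi}]\textrm{-modules }E.
\end{equation}
Suppose that some $H^2(L;E)$ is non-zero. It pairs non-trivially with $H^{n-2}(L;E^\vee)$, so by (\ref{eq:group}) the top class of $L$ is pulled back from $B\pi$. We can then choose $\xi$ to be pulled back from $B\pi$, and $b$ to be pulled back from $E\pi$. A primitive on $E\pi$ is unique up to coboundaries, so this gives a fixed point in $\mathcal{A}$, which is impossible.

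Hence $\bar{\pi}$, and therefore also $\pi$, has cohomological dimension at most $1$ over $\C$. By Dunwoody's theorem \cite{md}, a finitely generated group with this property is virtually free.
\end{proof}

\begin{proposition}\label{proposition:free}
The class $[L]$ is a root, and $\pi$ is free.
\end{proposition}
\begin{proof}
Keep $k=\C$, but now choose $\lambda$ so that its orthogonal in $\Z^I$ is $\Z[L]$. Then $t=0$, and $\cL$ consists of untwisted local systems. The constant one yields a non-zero finite-dimensional $\Pi^\lambda$-module. By (\ref{eq:trace}) and Theorem \ref{theorem:CB}, some multiple of $[L]$ is a root. Since $[L]$ is primitive, it is itself a root \cite{vk}. Orient $L$ so that $\alpha=[L]$ is positive.

Here coordinates refer to the orientations of Proposition \ref{proposition:model}. These agree with the ones in the introduction. Indeed, if adjacent spheres paired to $+1$, the Dehn twist of one along the other would be an exact Lagrangian sphere with class $\alpha_i-\alpha_{i'}$, which is not a root.

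We claim that every finite subgroup $H\subset\pi$ acts trivially on every finite-dimensional irreducible representation $E$ of $\pi$. Virtually free groups are residually finite, so the claim makes $\pi$ torsion-free, and hence free.

Suppose first that $\alpha$ is imaginary, so that $\lambda$ is of type (b). If the stalk of $G$ lies in a single degree, then (\ref{eq:UC}) shows that the stalk of $\cG$ is free over $O$. So passing from $G$ to $G_\eta$ does not change the character of $H$. Apply this to $E\otimes K$ and use Proposition \ref{proposition:generic}(i). It remains to show that $H$ acts trivially on the stalk of any object $G_r$ whose stalk lies in one degree, and for which $\psi G_r$ is the generic simple module of dimension $r\alpha$. Deforming the constant local system gives one such object $G_{r_0}$, on which $H$ acts trivially. If $(\alpha,\alpha)=0$, then $r=r_0=1$ and we are done. Otherwise, $G_r^{\oplus r_0}$ and $G_{r_0}^{\oplus r}$ deform to the same generic object, so their characters agree.

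Suppose next that $\alpha$ is real. Dehn twists along the $S_i$ act on homology by the simple reflections, so we may assume that $\alpha=\alpha_i$. Then $\chi(L)=2$, and Theorem \ref{theorem:mod2}(iii) gives $H^{\mathrm{odd}}(L;\C)=0$. By (\ref{eq:trace}) and Lemma \ref{lemma:finite}, a finite object of $\cD$ is a $\Z/m$-graded vector space at the vertex $i$ with an operator $\tau$ of degree $-1$.

Such an object has the odd endomorphism $v\mapsto(-1)^{|v|}\tau v$. For $\psi K$ this endomorphism must vanish, so $\psi K$ is a sum of shifts of the one-dimensional object $S$. The object $\psi(E\otimes K)$ is indecomposable, so its operator $\tau$ is invertible or nilpotent. In the first case it receives no morphisms from shifts of $S$, so $H^\ast(L;E)=0$, contradicting $\chi(L)\neq0$. In the second case it is an iterated extension of shifts of $S$. Then $E$ is unipotent, and hence trivial.
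\end{proof}

\subsection{The homotopy type}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
By Proposition \ref{proposition:free}, $\pi$ is free, say of rank $g$. By Theorem \ref{theorem:mod2}(iii), $([L],[L])=\chi(L)=2-2g$. We claim that
\begin{equation}\label{eq:universal}
H_j(\widetilde{L};\Z)=0\textrm{ for }2\leq j\leq n-2.
\end{equation}
If not, let $N=H_j(\widetilde{L};\Z)$ be the first non-zero group in this range. It is the first relative homology of the universal covers for the map of finite complexes $L\to B\pi$, so it is finitely presented over $\Z[\pi]$. Since $B\pi$ is a graph, $H^j(L;E)=\Hom_\pi(N,E)$ for every representation $E$.

We find a finite-dimensional quotient of $N$ by a linear version of M. Hall's argument. There is a prime field $\F$ with $N\otimes\F\neq0$. Let $N_0\subset N\otimes\F$ be spanned by the translates of the generators by words of length at most $R$, where $R$ bounds the words in the relations. Each free generator of $\pi$ restricts to an isomorphism between two subspaces of $N_0$. Extend it to an automorphism of $N_0$. The relations hold for this new action, so we obtain a non-zero homomorphism $N\to N_0$. If $\F=\mathbb{Q}$, reduce it modulo a large prime. Thus, for some $p$, there is a finite-dimensional irreducible representation $E_1$ over $\overline{\F}_p$ with $\Hom_\pi(N,E_1)\neq0$.

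If $\dim E_1=1$, put $E=E_1$. Otherwise $g\geq2$. Choose an irreducible $E_2$ with $\dim E_2>\dim E_1$ and $\dim E_1+\dim E_2\equiv1\bmod p$. Let $E$ be a non-split extension of $E_2$ by the submodule $E_1$, which exists because $\chi(B\pi)<0$. In both cases $E$ satisfies the hypotheses of Proposition \ref{proposition:vanishing}, and $H^j(L;E)\neq0$.

By Poincar\'{e} duality, the degrees $0,1,n-1,n$ contribute $(2-2g)\dim E$ to the Euler characteristic of $H^\ast(L;E)$, which is its full value. So $H^{j'}(L;E)\neq0$ for some even $j'$ with $2\leq j'\leq n-2$. This contradicts Proposition \ref{proposition:vanishing} and proves (\ref{eq:universal}).

Finally, let $P\subset L$ be a regular neighborhood of a wedge of $g$ circles representing a basis of $\pi$. Its double $P\cup P'$ is $\#^g(S^1\times S^{n-1})$. Since $n\geq4$, both $\partial P$ and $L\setminus\mathrm{int}(P)$ have fundamental group $\pi$. As $P'$ is aspherical, the inclusion $\partial P\to P'$ extends over $L\setminus\mathrm{int}(P)$. We obtain a map $L\to P\cup P'$ of degree one which is an isomorphism on $\pi_1$. With coefficients in $\Z[\pi]$, it is a homology isomorphism in degrees up to $n-2$ by (\ref{eq:universal}), and in degrees $n-1$ and $n$ by Poincar\'{e} duality. By Whitehead's theorem it is a homotopy equivalence.
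\end{proof}

\section{Generalizations}\label{section:general}

None of the statements in this section is proved here. The parity of $n$ enters because a graded commutative ring with a unit of odd degree has characteristic $2$. For odd $n$ we therefore learn nothing about odd torsion, and we lose the hereditary algebras used to study $\pi_1(L)$. We expect this to be a limitation of the method.

\begin{conjecture}
For odd $n\geq3$, every closed exact Lagrangian submanifold of $M_T$ is homotopy equivalent to a connected sum of $S^{n-1}$-bundles over $S^1$.
\end{conjecture}

Theorem \ref{theorem:main} resembles one half of Kac's theorem on indecomposable representations of quivers \cite{vk}. The other half would be the following. Dehn twists realize all real roots, and Example \ref{example:star} realizes some imaginary ones.

\begin{conjecture}
For even $n\geq4$, every primitive root of $T$ is the class of a closed exact Lagrangian submanifold of $M_T$.
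\end{conjecture}

Finally, the Milnor fibers $M_{p,q,r}$ considered in Section 5 of \cite{yl} are governed by weighted projective lines, much as plumbings are governed by quivers. Since these categories are again hereditary, it seems plausible that Theorem \ref{theorem:main} extends to the even-dimensional stabilizations of $M_{p,q,r}$. The first missing step is an analogue of Proposition \ref{proposition:model}.

\appendix

\section{Hereditary deformed preprojective algebras}\label{section:A}

By Auslander's theorem, global dimension can be tested on cyclic modules. Theorem \ref{theorem:hereditary} is thus a consequence of the following statement, which holds for any connected non-Dynkin quiver and any $\lambda$.

\begin{proposition}
Let $V$ and $W$ be $\Pi^\lambda$-modules. If $V$ has at most countable dimension and $W$ has no non-zero finite-dimensional quotient, then $\Ext^2(V,W)=0$.
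\end{proposition}
\begin{proof}
Given $h$, we must solve $D(f)=h$, with $D$ as in (\ref{eq:D}). All subspaces below are graded by the vertices. For a finite-dimensional subspace $U\subset V$, put
\[
U^\circ=\{v\in U\mid av\in U\textrm{ for all }a\in\overline{Q}\},\qquad\partial U=\dim U-\dim U^\circ.
\]
A \textit{solution on $U$} is a family of maps $f_a$ defined on $U$ which satisfies $D(f)=h$ on $U^\circ$. Call $U$ \textit{convex} if $\partial U\leq\partial U'$ for every finite-dimensional $U'\supset U$. Since $\partial$ takes values in the non-negative integers, the zero subspace is convex, and every finite-dimensional subspace lies in a convex one. So $V$ is the union of an increasing sequence of convex subspaces starting with $0$. It is enough to show that a solution on a convex $U$ extends to any finite-dimensional $U'\supset U$.

Put $A=(U')^\circ/U^\circ$ and $B=U'/U$. Let $c:A\to B$ be induced by the inclusion, and $c_a:A\to B$ by the arrow $a\in\overline{Q}$. Extend the given solution arbitrarily to $U'$, and try to correct it by maps vanishing on $U$. This is possible provided that the map
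\begin{equation}\label{eq:correct}
\bigoplus_{(a:i\to i')\in\overline{Q}}\Hom(B_i,W_{i'})\to\bigoplus_i\Hom(A_i,W_i),\qquad f\mapsto\sum_{a\in Q}\left(af_{a^\ast}c-f_{a^\ast}c_a+f_ac_{a^\ast}-a^\ast f_ac\right)
\end{equation}
is onto.

Since $A$ is finite-dimensional, every linear functional on the target is $\tr(\phi\circ\,\cdot\,)$ for a graded linear map $\phi:W\to A$. It vanishes on the image of (\ref{eq:correct}) exactly when
\begin{equation}\label{eq:phi}
c\,\phi\,a=c_a\phi\quad\textrm{for all }a\in\overline{Q}.
\end{equation}
Assume this, and put $A'=\phi(W)$ and $B'=c(A')$. By (\ref{eq:phi}), $c_a(A')\subset B'$ for all $a$. Let $U''\subset U'$ be the preimage of $B'$. Then $(U'')^\circ$ contains the preimage of $A'$, so
\[
\partial U\leq\partial U''\leq\partial U+\dim B'-\dim A'.
\]
Hence $c$ is injective on $A'$. Now (\ref{eq:phi}) shows that $\ker\phi$ is a submodule of $W$. It has finite codimension, so $\phi=0$ by our assumption on $W$. Therefore (\ref{eq:correct}) is onto.
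\end{proof}

\end{document}
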